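\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sn}{\mathbb{S}_n}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\prank}{\mathrm{rk}_p}
\newcommand{\one}{\mathbf{1}}
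\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title[The Balmer spectrum of $K(n)$-local representations]{The Balmer spectrum of the $K(n)$-local representations of a compact Lie group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every compact Lie group $G$, we classify the thick tensor ideals of dualizable $K(n)$-local spectra with $G$-action. This is the equivariant form of the Hovey--Strickland conjecture. A prime is given by a height and an abelian $p$-torsion subgroup of $G$, which need not be closed. Inclusions of primes obey the $p$-rank formula known for genuine spectra over finite abelian groups. The main step extends Chai's invariant ideal conjecture, recently proved for the Lubin--Tate ring, to the Lubin--Tate cohomology of tori. We also prove a Benson--Carlson--Rickard theorem for Lubin--Tate theory.
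\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Extended Abstract}

The thick subcategory theorem of Hopkins and Smith \cite{HS98} has been extended in two directions. One adds a group action. Balmer and Sanders \cite{BS17} found the points of the Balmer spectrum of finite genuine $G$-spectra for finite $G$. Barthel, Hausmann, Naumann, Nikolaus, Noel and Stapleton \cite{BHN+} found its topology for abelian $G$, where the $p$-ranks of subquotients measure how far the chromatic type of fixed points can drop. Abelian compact Lie groups were treated in \cite{BGH20}, and extraspecial $2$-groups in \cite{KL24}. The answer for all finite groups, predicted by Kuhn and Lloyd, has now been obtained in \cite{OAI-cyc} and \cite{BHLM}.

The other direction replaces finite spectra by dualizable $K(n)$-local spectra, most of which are not localizations of finite ones. Hovey and Strickland \cite{HS99} conjectured a classification of their thick tensor ideals. Barthel, Heard and Naumann \cite{BHN22} reduced it to a conjecture of Chai \cite{Cha96} about the Lubin--Tate ring, and settled height two. A proof at all heights appears in \cite{OAI-chai}.

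Here we combine the two directions, for all compact Lie groups. The objects are homotopy coherent actions on dualizable $K(n)$-local spectra, with no fixed point data attached. We show that the abelian formula of \cite{BHN+} describes the whole Balmer spectrum, whether or not $G$ is abelian, once one admits subgroups that are not closed. These subgroups produce a continuum of primes as soon as $G$ has rank at least two. They come from a classification of the subvarieties of powers of the universal Lubin--Tate formal group that are stable under the Morava stabilizer group.

\subsection*{Detailed description of the results}

Fix a prime $p$ and an integer $n\ge1$. Let $E$ be the Lubin--Tate spectrum of the Honda formal group of height $n$ over $\F_{p^n}$, and let $\Sn$ be the automorphism group of that formal group. Write
\[ R=\pi_0E=W(\F_{p^n})[[u_1,\dots,u_{n-1}]],\qquad u_0=p,\qquad I_m=(u_0,\dots,u_{m-1}), \]
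and let $\cG$ be the universal deformation over $R$. Let $\cD$ be the $\infty$-category of dualizable $K(n)$-local spectra, and let $\cE=\Perf(E)$. For a topological group $G$ put
\[ \cD_G=\Fun(BG,\cD),\qquad \cE_G=\Fun(BG,\cE). \]
Both are rigid, so all their thick $\otimes$-ideals are radical. We write $\langle X\rangle$ for the thick $\otimes$-ideal generated by $X$, and $X^\vee$ for the dual. The assignment $X\mapsto EX:=L_{K(n)}(E\otimes X)$ is a symmetric monoidal functor $\cD_G\to\cE_G$ \cite[Thm.~8.6]{HS99}.

Call a discrete group \emph{admissible} if it is isomorphic to $(\Z/p^\infty)^d\times F$ with $F$ a finite abelian $p$-group. The admissible subgroups of a compact Lie group are its abelian subgroups in which every element has $p$-power order. As in \cite{BHN+}, we set $\prank(A)=\dim_{\F_p}(A\otimes\F_p)$. Divisible summands do not contribute to this number.

For admissible $A$, let $A^*=\Hom(A,\Z/p^\infty)$, a finitely generated $\Z_p$-module, and let $R_A=E^0(BA)$. A choice of coordinate on $\cG$ gives Euler classes $e_\chi\in R_A$ for $\chi\in A^*$. The complete local ring $R_A$ represents $\Hom(A^*,\cG)$, with universal point $\chi\mapsto e_\chi$; cf.~\cite[Prop.~5.12]{HKR00}. For $B\subseteq A$, the ring $R_B$ is the quotient of $R_A$ by the classes $e_\chi$ with $\chi|_B=0$, and we regard $\Spec R_B$ as a closed subset of $\Spec R_A$.

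A prime $\fq\subset R_A$ has two invariants. Its \emph{height} $h(\fq)$ is the largest $m\le n$ with $I_m\subseteq\fq$. (For height in the sense of commutative algebra we say codimension.) Its \emph{isotropy} $A(\fq)\subseteq A$ is the common kernel of the submodule
\[ K(\fq)=\{\chi\in A^*\mid e_\chi\in\fq\}. \]
We call $\fq$ \emph{faithful} if $A(\fq)=A$. Faithful primes of height $m$ exist precisely when $m\le n-\prank(A)$, and then there is a smallest one, $\fp(A,m)$; see Proposition \ref{prop:standard}.

For $M\in\cE_A$, let $\supp_A(M)\subseteq\Spec R_A$ be the zero set of the annihilator of $\mathrm{id}_M$. For an admissible subgroup $A\subseteq G$ and $0\le m\le n-\prank(A)$, put
\[ \cP_G(A,m)=\{X\in\cD_G\mid \fp(A,m)\notin\supp_A(EX|_A)\}. \]

\begin{thm}\label{thm:main}
Let $G$ be a compact Lie group. The prime ideals of $\cD_G$ are exactly the $\cP_G(A,m)$, and the following are equivalent:
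\begin{enumerate}[label=\roman*)]
\item We have $\cP_G(B,l)\subseteq\cP_G(A,m)$.
\item Some conjugate $B'$ of $B$ satisfies $B'\subseteq A$ and $l\ge m+\prank(A/B')$.
\end{enumerate}
The space $\Spc(\cD_G)$ is Noetherian. Thus the thick $\otimes$-ideals of $\cD_G$ correspond bijectively to the sets of pairs which, with $(A,m)$, contain every $(B,l)$ satisfying ii).
\end{thm}

For the trivial group this is the Hovey--Strickland conjecture. The comparison with finite $G$-spectra depends on the group.

\begin{cor}\label{cor:finite}
If $G$ is finite, then $\cD_G$ has finitely many thick $\otimes$-ideals, and each is generated by the $K(n)$-localization of a finite genuine $G$-spectrum. If $G$ has rank at least two, then $\cD_G$ has continuum many primes, and continuum many of its finitely generated thick $\otimes$-ideals are not generated by localizations of finite $G$-spectra.
\end{cor}

The group $\Sn$ acts on $E$, and hence on $R_A$. Call a prime of $R_A$ \emph{stable} if its stabilizer has finite index. Subgroups of finite index in $\Sn$ are open, so it would be equivalent to ask for an open stabilizer. We use Chai's conjecture in the following form.

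\begin{thm}[\cite{OAI-chai}]\label{thm:chai}
The stable primes of $R$ are $I_0,\dots,I_n$.
\end{thm}

This theorem comes from a recent preprint. For $n\le2$ it is also in the published literature \cite{BHN22}. Our main algebraic result extends it to all admissible groups.

\begin{thm}\label{thm:stable}
Let $A$ be admissible. The stable primes of $R_A$ are exactly the $\fp(B,m)$ with $B\subseteq A$ and $0\le m\le n-\prank(B)$.
\end{thm}

For $A=(\Z/p^\infty)^d$ we have $R_A=R[[t_1,\dots,t_d]]$. In this case the theorem says that a stable subvariety of $\cG^d$ is cut out, up to passing to a component, by a height condition and by $\Z_p$-linear equations. The closest analogue is the classification by Hausmann and Meier \cite{HM25} of the invariant primes of equivariant Lazard rings. There, invariance refers to all changes of coordinate, and only closed subgroups occur.

Our last result does not depend on Theorem \ref{thm:chai}. Let $\cV_G$ be the set of conjugacy classes of pairs $(A,\fq)$, with $A\subseteq G$ admissible and $\fq\subset R_A$ faithful. Give it the finest topology for which all the maps
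\[ j_A\colon\Spec R_A\longrightarrow\cV_G,\qquad \fq\longmapsto(A(\fq),\fq) \]
are continuous.

\begin{thm}\label{thm:bcr}
For every compact Lie group $G$, there is a homeomorphism $\Spc(\cE_G)\cong\cV_G$, and this space is Noetherian.
\end{thm}

This is an analogue for $E$ of the theorem of Benson, Carlson and Rickard \cite{BCR97}. For finite $G$, the spectrum of the thick subcategory generated by permutation modules was computed in \cite{BCHNP}. To our knowledge it is open whether that subcategory is all of $\cE_G$; see \cite{Tre15} and its appendix by Mathew. Our proof does not need an answer to this question.

\subsection*{Outline of the proof of Theorem \ref{thm:main}}

Descent along $E$ and along a flag manifold reduces the comparison of two thick ideals to the categories $\cE_A$. We classify the thick ideals there by coinducing endomorphism algebras to a torus, whose $E$-cohomology is regular. The passage to a regular ring is modelled on arguments in modular representation theory, such as \cite{CI15}.

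Objects coming from $\cD_A$ have $\Sn$-invariant supports, so Theorem \ref{thm:stable} limits the supports that can occur. To prove that theorem, we first find a torsion section inside any stable subvariety of $\cG^d$. We then complete along this section and apply Chai's rigidity theorem for formal groups over a field \cite{Cha08}. Characteristic zero requires a further argument with the logarithm. Finally, the finite complexes of \cite{BHN+}, coinduced along $p$-adic subgroups, realize all the remaining supports.

The argument uses that $E$ is descendable in the $K(n)$-local category, so it says nothing about dualizable $T(n)$-local spectra. In particular, we do not extend the blue-shift theorem \cite[Thm.~1.5]{BHN+} for $L_n^fS^0$ to non-abelian groups.

\subsection*{Organization of the paper}

Section \ref{sec:proofs} deduces Theorems \ref{thm:main} and \ref{thm:bcr} and Corollary \ref{cor:finite} from results about admissible groups. The topological one, Theorem \ref{thm:abelian}, is proved in Section \ref{sec:abelian}. The algebraic ones, Proposition \ref{prop:standard} and Theorem \ref{thm:stable}, are proved in Section \ref{sec:stable}.

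\section{Proofs of the main results}\label{sec:proofs}

Besides Theorem \ref{thm:stable}, we need two statements whose proofs are deferred.

\begin{thm}\label{thm:abelian}
Let $A$ be admissible and $M,N\in\cE_A$.
\begin{enumerate}[label=\roman*)]
\item We have $M\in\langle N\rangle$ if and only if $\supp_A(M)\subseteq\supp_A(N)$.
\item We have $\supp_A(M\otimes N)=\supp_A(M)\cap\supp_A(N)$, and every closed subset of $\Spec R_A$ is a support.
\item For a homomorphism $f\colon B\to A$ of admissible groups, $\supp_B(f^*M)$ is the preimage of $\supp_A(M)$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:standard}
Let $A$ be admissible. The ring $R_A$ has a faithful prime of height $m$ if and only if $0\le m\le n-\prank(A)$. In that case there is one, $\fp(A,m)$, such that for every prime $\fq\subset R_A$,
\[ \fp(A,m)\subseteq\fq\quad\Longleftrightarrow\quad h(\fq)\ge m+\prank(A/A(\fq)). \]
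\end{prop}

In what follows, $\cC$ stands for either $\cD$ or $\cE$. For $X\in\cD_A$ we abbreviate $\supp_A(EX)$ to $\supp_A(X)$. If $\Lambda\in\cE_A$ is an algebra, then the annihilator of $\mathrm{id}_\Lambda$ is the annihilator of the ring $\pi_*\Lambda^{hA}$. Also, $M$ and the algebra $M\otimes M^\vee$ have the same support.

We first show that admissible groups can be replaced by Lie groups.

\begin{lemma}\label{lem:model}\leavevmode
\begin{enumerate}[label=\roman*)]
\item Let $L$ be an abelian compact Lie group such that $\pi_0L$ is a $p$-group, and let $A=L[p^\infty]$ be its discrete subgroup of $p$-power torsion elements. Then restriction $\cC_L\to\cC_A$ is an equivalence.
\item Every inclusion $B\subseteq A$ of admissible groups is isomorphic to $L'[p^\infty]\subseteq L[p^\infty]$, where $L'\subseteq L$ are closed subgroups of a torus whose component groups are $p$-groups.
\end{enumerate}
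\end{lemma}

\begin{proof}
i) The fibre $\Phi$ of $q\colon BA\to BL$ is a $K(\Z[1/p]^d,1)$, which is mod $p$ acyclic. Objects of $\cC$ are $p$-complete, so $X\to q_*q^*X$ is an equivalence and $q^*$ is fully faithful. It remains to see that every $Y\in\cC_A$ is constant on $\Phi$, for then $q^*q_*Y\to Y$ is an equivalence too.

Let $Y_0$ be the underlying object, and let $(V_j)$ be a cofinal tower of generalized Moore spectra of type $n$. The groups $\pi_*(\End(Y_0)\otimes V_j)$ are degreewise finite, with limit $\pi_*\End(Y_0)$; see \cite[\S\S 7, 8]{HS99}. Hence $\pi_0\Aut(Y_0)$ is residually finite. The image of $\pi_1\Phi$ in $A$ is divisible, so it maps trivially to $\pi_0\Aut(Y_0)$. The classifying map $\Phi\to B\!\Aut(Y_0)$ therefore lifts to the universal cover. This cover is simply connected and $p$-complete, so the map is null.

ii) Write $A^*=\Z_p^r/K_0$ and $B^*=\Z_p^r/K_1$ with $K_0\subseteq K_1$. Choose a basis in which the saturations of $K_0$ and $K_1$ are coordinate submodules. Then $K_i$ is the closure of $K_i\cap\Z^r$. Take for $L$ and $L'$ the Pontryagin duals of the groups $\Z^r/(K_i\cap\Z^r)$.
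\end{proof}

For a closed subgroup $H\subseteq G$, coinduction $\Coind_H^G\colon\cC_H\to\cC_G$ is fibrewise a limit over the compact manifold $G/H$. It preserves algebras, commutes with $X\mapsto EX$, and satisfies the projection formula. We use two further properties.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} Let $H'\subseteq G$ be closed. An $H'$-cell structure on $G/H$ gives a finite filtration of $(\Coind_H^GY)|_{H'}$. Its layers are sums of shifts of objects $\Coind_S^{H'}Y$, where $S=H'\cap gHg^{-1}$ acts on $Y$ through conjugation by $g^{-1}$.
\item\label{C2} Let $S$ be an abelian compact Lie group, and let $S_{(p)}\subseteq S$ be the preimage of the Sylow $p$-subgroup of $\pi_0S$. Then every $Y\in\cC_S$ is a retract of $\Coind_{S_{(p)}}^S(Y|_{S_{(p)}})$.
\end{enumerate}

From now on, $G$ is a compact Lie group. By Theorem \ref{thm:abelian}, iii), each $X\in\cC_G$ has a closed support $\supp(X)\subseteq\cV_G$, characterized by
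\[ j_A^{-1}\supp(X)=\supp_A(X|_A)\quad\text{for all admissible }A\subseteq G. \]
By the same theorem, $\supp$ is a support datum in the sense of \cite{Bal05}.

Choose an embedding $G\subseteq U(N)$ and let $\mathrm{Fl}$ be the manifold of complete flags in $\mathbb{C}^N$. Its isotropy groups are abelian and fall into finitely many conjugacy classes, represented by $S_1,\dots,S_s$. Put $A_i=S_i[p^\infty]$. Every abelian subgroup of $G$ fixes a flag, so the images of the maps $j_{A_i}$ cover $\cV_G$. In particular, $\cV_G$ is Noetherian.

\begin{prop}\label{prop:detect}
If $X,Y\in\cC_G$ and $\supp(X)\subseteq\supp(Y)$, then $X\in\langle Y\rangle$.
\end{prop}

\begin{proof}
Let $\xi\colon W\to\one$ be the fibre of the coevaluation $\one\to Y\otimes Y^\vee$. Recall that
\begin{equation}\label{eq:xi}
X\in\langle Y\rangle\quad\Longleftrightarrow\quad X\otimes\xi^{\otimes k}=0\ \text{ for some }k.
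\end{equation}
Indeed, the objects satisfying the condition on the right form a thick $\otimes$-ideal containing $Y$. Conversely, the condition makes $X$ a retract of $X\otimes\mathrm{cofib}(\xi^{\otimes k})$, which lies in $\langle Y\rangle$.

Suppose that $\cC=\cD$. We work in $\Fun(BG,\mathrm{Sp}_{K(n)})$, with the $K(n)$-local tensor product. Let $\mathcal{I}$ be the thick $\otimes$-ideal of those $Z$ with $Z\otimes X\otimes\xi^{\otimes k}=0$ for some $k$. We must show that $\one\in\mathcal{I}$.

By Theorem \ref{thm:abelian} and Lemma \ref{lem:model}, the restriction of $EX$ to $(S_i)_{(p)}$ lies in the ideal generated by that of $EY$. Then \eqref{eq:xi}, \ref{C2} and the projection formula show that $\Coind_{S_i}^GE\in\mathcal{I}$, where $E$ has the trivial action. Induction over the cells of $\mathrm{Fl}$ gives $E^{\mathrm{Fl}}\in\mathcal{I}$. By the projective bundle theorem, $E$ is an equivariant retract of $E^{\mathrm{Fl}}$, so $E\in\mathcal{I}$. This use of flag manifolds goes back to Quillen; cf.~\cite{HKR00,MNN19}. Finally, by the Hopkins--Ravenel theorem, the $K(n)$-local sphere lies in the thick $\otimes$-ideal generated by $E$ \cite[Prop.~10.10]{Mat16}. Hence $\one\in\mathcal{I}$.

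For $\cC=\cE$, the same argument applies inside $\cE_G$, without the last step.
\end{proof}

The subgroup $A$ in the next statement need not be closed.

\begin{prop}\label{prop:coinduce}
Let $A\subseteq G$ be admissible and let $\Lambda_0\in\cC_A$ be an algebra. Then there is an algebra $\Lambda\in\cC_G$ with $\supp(\Lambda)=j_A(\supp_A\Lambda_0)$.
\end{prop}

\begin{proof}
The closure $H$ of $A$ is abelian, and $\pi_0H$ is a $p$-group. Put $A'=H[p^\infty]$. Lemma \ref{lem:model} identifies the restriction $\cC_{A'}\to\cC_A$ with restriction along an inclusion of Lie groups, so it has a right adjoint given by coinduction. Let $\Lambda_1\in\cC_{A'}\simeq\cC_H$ be the image of $\Lambda_0$ under this adjoint, and let $\Lambda=\Coind_H^G\Lambda_1$.

To compute supports we may assume that $\cC=\cE$. Since $\Lambda_1^{hA'}\simeq\Lambda_0^{hA}$, we have $\supp_{A'}\Lambda_1=\supp_A\Lambda_0$. The counit $\Lambda|_H\to\Lambda_1$ is a map of algebras, so $\supp(\Lambda)$ contains $j_A(\supp_A\Lambda_0)$.

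For the other inclusion, let $B\subseteq G$ be admissible with closure $H'$. We may enlarge $B$ to $H'[p^\infty]$. By \ref{C1} and \ref{C2}, the $E^{BB}$-module $\Lambda^{hB}\simeq\Lambda^{hH'}$ is built, by finitely many extensions and retracts, from shifts of modules $\Lambda_1^{hS_{(p)}}$ with $S=H'\cap gHg^{-1}$. So $\supp_B(\Lambda)$ lies in the union of the corresponding sets $\supp_{S[p^\infty]}(\Lambda_1)$. By Theorem \ref{thm:abelian}, iii), conjugation by $g^{-1}$ carries each of these into $\supp_{A'}\Lambda_1$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bcr}]
By Theorem \ref{thm:abelian}, ii) and Proposition \ref{prop:coinduce}, the image under $j_A$ of any closed set is a support, and in particular is closed. Hence the closure of $j_A(\fq)$ is $j_A(V(\fq))$. Using the maps $j_{A_i}$, we see that every closed subset of $\cV_G$ is a finite union of closures of points, and is the support of an object.

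Suppose that $(A,\fq)$ and $(B,\fq')$ have the same closure. Then $A$ and $B$ are subconjugate to one another. An injective endomorphism of an admissible group is bijective, so they are conjugate, and we may assume that $A=B$. Now $\fq$ contains a conjugate of $\fq'$ and vice versa. The two primes thus have the same codimension and are conjugate. So every irreducible closed set has a unique generic point.

Let $\mathcal{J}$ be a thick $\otimes$-ideal, and let $\sigma$ be the union of the supports of its objects. If $\supp(X)\subseteq\sigma$, then the finitely many generic points of $\supp(X)$ lie in the support of a single object of $\mathcal{J}$. Thus $X\in\mathcal{J}$ by Proposition \ref{prop:detect}. Conversely, every specialization closed set is a union of supports. So $\supp$ is a classifying support datum, and \cite[Thm.~5.2]{Bal05} gives the homeomorphism.
\end{proof}

For $\cD_G$ we need to know which supports occur. The key examples are supplied by \cite{BHN+}.

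\begin{lemma}\label{lem:realize}
Let $A$ be admissible and $0\le m\le n-\prank(A)$. There is an algebra $\Lambda_0\in\cD_A$ with $\supp_A\Lambda_0=V(\fp(A,m))$.
\end{lemma}

\begin{proof}
Let $F$ be the quotient of $A$ by its maximal divisible subgroup. By Proposition \ref{prop:standard}, $V(\fp(A,m))$ is the preimage of $V(\fp(F,m))$. By Theorem \ref{thm:abelian}, iii), we may therefore assume that $A$ is finite.

According to \cite[Thm.~1.3]{BHN+}, a function $f$ on the subgroups of $A$ is the type function $B\mapsto\mathrm{type}(\Phi^BY)$ of a finite $p$-local genuine $A$-spectrum $Y$ if and only if $f(B)\le f(B')+\prank(B'/B)$ for all $B\subseteq B'$. Apply this to $f(B)=m+\prank(A/B)$, and put $Z=Y\otimes Y^\vee$. Let $\Lambda_0$ be the $K(n)$-localization of the underlying spectrum of $Z$, with its action.

Let $\fq\subset R_A$ be a prime with isotropy $B$. We may test whether $\fq\in\supp_A\Lambda_0$ after restricting to $B$, where $\fq$ is faithful. Inverting the Euler classes of the non-trivial characters of $B$ turns fixed points into geometric fixed points; cf.~\cite[\S3]{BHN+}. As $Z$ is finite, we obtain
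\[ \big((E\otimes Z)^{hB}\big)_\fq\simeq (E^{BB})_\fq\otimes_E(E\otimes\Phi^BZ). \]
If $f(B)>n$, this vanishes. Otherwise, by the thick subcategory theorem, $E\otimes\Phi^BZ$ generates the same thick subcategory of $\Perf(E)$ as $E/I_{f(B)}$. So the localization is non-zero exactly when $h(\fq)\ge f(B)$. By Proposition \ref{prop:standard}, this says that $\fp(A,m)\subseteq\fq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Sigma_G\subseteq\cV_G$ be the subspace of the points $(A,\fp(A,m))$. By Proposition \ref{prop:standard}, $(B,\fp(B,l))$ lies in the closure of $(A,\fp(A,m))$ exactly when condition ii) of the theorem holds.

By Theorem \ref{thm:stable}, every $\Sn$-invariant closed subset of $\Spec R_{A_i}$ is a finite union of sets $V(\fp(B,m))$, because $\Sn$ permutes its finitely many generic points. We apply this twice.

First, let $X\in\cD_G$. The group $\Sn$ acts semilinearly on $\pi_*(E(X\otimes X^\vee))^{hA_i}$, so $\supp_{A_i}(X)$ is invariant. Hence $\supp(X)$ is a finite union of closures of points of $\Sigma_G$, and is determined by $\supp(X)\cap\Sigma_G$.

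Second, let $Z$ be closed in $\Sigma_G$. The primes $\fp(B,m)$ are fixed by $\Sn$, so the closure of $j_{A_i}^{-1}(Z)$ is invariant. Hence $Z$ is a finite union of closures, in $\Sigma_G$, of points. By Lemma \ref{lem:realize} and Proposition \ref{prop:coinduce}, it has the form $\supp(X)\cap\Sigma_G$ with $X\in\cD_G$.

Thus $\Sigma_G$ is Noetherian, and its irreducible closed subsets have unique generic points. As in the proof of Theorem \ref{thm:bcr}, Proposition \ref{prop:detect} shows that $X\mapsto\supp(X)\cap\Sigma_G$ is a classifying support datum on $\cD_G$. By \cite[Thm.~5.2]{Bal05}, the map $\Sigma_G\to\Spc(\cD_G)$ that sends $(A,\fp(A,m))$ to $\cP_G(A,m)$ is a homeomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
If $G$ is finite, so is $\Sigma_G$. The algebras realizing the closures of its points are localizations of the finite $G$-spectra $\Coind_A^G(Y\otimes Y^\vee)$.

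Now let $T\subseteq G$ be a maximal torus, of rank $r\ge2$. Its subgroups $A\cong\Z/p^\infty$ are parametrized by $\mathbb{P}^{r-1}(\Q_p)$. Two of them that are conjugate in $G$ are conjugate under the finite group $N_G(T)/T$. So there are continuum many primes $\cP_G(A,n)$, and clearly there are at most continuum many primes in all. Suppose that the ideal supported on the closure of $(A,n)$ is generated by localizations of finite $G$-spectra. Then one of these has exactly that closure as its support. Since there are only countably many finite $p$-local $G$-spectra, this happens for only countably many $A$.
\end{proof}

\section{Thick ideals over Lubin--Tate theory}\label{sec:abelian}

In this section we prove Theorem \ref{thm:abelian}. The starting point is the case of a torus, which is an instance of the unipotence results of \cite[\S7]{MNN17}.

\begin{lemma}\label{lem:torus}
For a torus $T$, homotopy fixed points give an equivalence $\cE_T\simeq\Perf(E^{BT})$.
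\end{lemma}

\begin{proof}
Write $E^0(BT)=R[[t_1,\dots,t_r]]$. The functor $\Perf(E^{BT})\to\cE_T$ that sends $E^{BT}$ to $\one$ is fully faithful. By the Thom isomorphism, $\Coind_1^TE$ is the iterated cofibre of $t_1,\dots,t_r$ on $\one$. So for $M\in\cE_T$ and $P=M^{hT}$, the quotient $P/(t_1,\dots,t_r)$ is the underlying $E$-module of $M$, which has finitely generated homotopy.

The module $P$ is complete with respect to $(t_1,\dots,t_r)$, being the limit over the skeleta of $BT$. By the derived Nakayama lemma, applied one variable at a time, $\pi_*P$ is finitely generated. As $E^0(BT)$ is regular, $P$ is perfect. The counit $P\otimes_{E^{BT}}\one\to M$ is an equivalence, because on underlying modules it is the identification of $P/(t_1,\dots,t_r)$ just made.
\end{proof}

We recall the thick subcategory theorem for an even periodic $\mathbb{E}_\infty$-ring with regular Noetherian $\pi_0$ \cite[\S2]{Mat15}. For perfect modules $P$ and $P'$, it says that $P$ lies in the thick subcategory generated by $P'$ if the support of $\pi_*P$ is contained in that of $\pi_*P'$.

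For elements $b_1,\dots,b_s$ generating an ideal $\fb\subseteq R_A$, let $\Kos(\fb)\in\cE_A$ be the tensor product of the cofibres of the maps $b_i\colon\one\to\one$. We need three elementary facts.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} If $M\in\langle N\rangle$, then $\supp_AM\subseteq\supp_AN$. Indeed, the objects on which a given element of $R_A$ is nilpotent form a thick $\otimes$-ideal.
\item\label{K2} We have $\supp_A\Kos(\fb)=V(\fb)$. The $b_i^2$ act as zero, which gives one inclusion. For the other, $\pi_*\Kos(\fb)^{hA}$ has support $V(\fb)$ by Nakayama's lemma.
\item\label{K3} If $\supp_AM\subseteq V(\fb)$, then $M\in\langle\Kos(\fb)\rangle$. Indeed, for large $k$ the object $M$ is a retract of its tensor product with the cofibres of the $b_i^k$.
\end{enumerate}
By \ref{K2} and \ref{K3}, the ideal $\langle\Kos(\fb)\rangle$ depends only on $V(\fb)$.

\begin{prop}\label{prop:koszul}
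If $M\in\cE_A$ and $\supp_AM=V(\fa)$, then $\langle M\rangle=\langle\Kos(\fa)\rangle$.
\end{prop}

\begin{proof}
By \ref{K3}, it suffices to show that $\Kos(\fa)\in\langle M\rangle$. Use Lemma \ref{lem:model} to write $A=L[p^\infty]$ with $L$ closed in a torus $T$, and regard $M$ as an object of $\cE_L$. Let $\tilde\fa$ be the preimage of $\fa$ under the surjection $E^0(BT)\to R_A$, and put $\Lambda=M\otimes M^\vee$.

We have $(\Coind_L^T\Lambda)^{hT}\simeq\Lambda^{hL}$. The homotopy of this ring spectrum has support $V(\tilde\fa)$ over $E^0(BT)$. By Lemma \ref{lem:torus} and the thick subcategory theorem just recalled, $\Kos(\tilde\fa)$ lies in the thick subcategory of $\cE_T$ generated by $\Coind_L^T\Lambda$.

Now restrict to $L$. Since $T$ is abelian, all the subgroups $S$ in \ref{C1} equal $L$, and all the conjugations are trivial. Hence $(\Coind_L^T\Lambda)|_L$ is a finite extension of shifts of $\Lambda$, and lies in $\langle M\rangle$. The restriction of $\Kos(\tilde\fa)$ is a Koszul object on a set of generators of $\fa$, so we are done.
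\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Let $V(\fa)$ and $V(\fb)$ be the supports of $M$ and $N$. Part i) follows from \ref{K1}, \ref{K3} and Proposition \ref{prop:koszul}. The proposition also gives
\[ \langle M\otimes N\rangle=\langle\Kos(\fa+\fb)\rangle\qquad\text{and}\qquad\langle f^*M\rangle=\langle\Kos(\fa R_B)\rangle. \]
So ii) and iii) follow from \ref{K1} and \ref{K2}.
\end{proof}

\section{Stable prime ideals}\label{sec:stable}

It remains to prove Proposition \ref{prop:standard} and Theorem \ref{thm:stable}. We construct the primes $\fp(A,m)$ from Drinfeld level structures; compare \cite{Str97}.

\begin{proof}[Proof of Proposition \ref{prop:standard}]
First let $A$ be finite and killed by $p^k$. Let $\kappa$ be an algebraically closed field and $R\to\kappa$ a point of height $l$. Then $\cG[p^k](\kappa)\cong(\Z/p^k)^{n-l}$, and extensions $R_A\to\kappa$ correspond to homomorphisms $\phi\colon A^*\to\cG[p^k](\kappa)$. The corresponding prime $\fq$ has $K(\fq)=\ker\phi$. This shows that a faithful prime of height $m$ can exist only if $\prank(A)\le n-m$. Assume that this inequality holds.

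Let $R'$ be Drinfeld's ring of level $p^k$, with universal level structure $\lambda\colon(\Z/p^k)^n\to\cG(R')$. It is finite flat over $R$ and carries an action of $GL_n(\Z/p^k)$. It is a regular local ring, and the images $\lambda(b_1),\dots,\lambda(b_n)$ of the standard basis form a regular system of parameters \cite[Prop.~4.3]{Dri74}. An extension of $R\to\kappa$ to $R'$ gives a surjection $(\Z/p^k)^n\to\cG[p^k](\kappa)$, whose kernel is free of rank $l$. By the action of $GL_n$, every surjection arises in this way.

The prime $\fr=(\lambda(b_1),\dots,\lambda(b_m))$ has codimension $m$, and its height is at least $m$. So $\fr\cap R=I_m$, and the kernel of $\lambda$ modulo $\fr$ is exactly the span of $b_1,\dots,b_m$. Choose an injection $\iota$ of $A^*$ into the span of $b_{m+1},\dots,b_n$. Then $\lambda\iota$ defines a map $R_A\to R'$, and we let $\fp(A,m)$ be the preimage of $\fr$. It is faithful of height $m$.

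Let $\fq$ have height $l$, and put $K=K(\fq)$, so that $\prank(K)=\prank(A/A(\fq))$. Suppose that $\fq\supseteq\fp(A,m)$. By going up, $\fq$ is the preimage of a prime containing $\fr$. Then $K$ embeds in the quotient of a free $\Z/p^k$-module of rank $l$ by the span of $b_1,\dots,b_m$. Hence $\prank(K)\le l-m$.

Conversely, suppose that $\prank(K)\le l-m$, and let $\phi$ be a geometric point at $\fq$. Choose an injection $K\to(\Z/p^k)^{l-m}$ and extend it to a map $\alpha$ on $A^*$. Then
\[ (\alpha,\phi)\colon A^*\longrightarrow(\Z/p^k)^{l-m}\times\cG[p^k](\kappa)\cong(\Z/p^k)^{n-m} \]
is injective. Any two injections of $A^*$ into $(\Z/p^k)^{n-m}$ differ by an automorphism of the target. So there is a surjection $(\Z/p^k)^n\to\cG[p^k](\kappa)$ that kills $b_1,\dots,b_m$ and restricts to $\phi$ along $\iota$. It comes from a point of $R'/\fr$, and therefore $\fq\supseteq\fp(A,m)$.

For general $A$, let $F$ be the quotient by the maximal divisible subgroup. Then $R_A\cong R_F[[t_1,\dots,t_d]]$, and we put $\fp(A,m)=\fp(F,m)R_A$. This is a prime of height $m$. It is faithful because the Euler class of a character of infinite order is non-zero even modulo the maximal ideal of $R_F$. For any prime $\fq\subset R_A$, the prime $\fq\cap R_F$ has the same height, and its isotropy is the image $\bar B$ of $A(\fq)$ in $F$. Since $\prank(F/\bar B)=\prank(A/A(\fq))$, the assertions follow from the finite case.
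\end{proof}

The action of $\Sn$ preserves the ideals $I_m$ and $(e_\chi)$. It therefore preserves height and isotropy, and fixes every $\fp(B,m)$. The centre $\Z_p^\times\subseteq\Sn$ acts trivially on $R$, and we normalize its action so that $\ell$ sends $e_\chi$ to $e_{\ell\chi}$. We will often use that a group preserving an ideal in a Noetherian ring has a subgroup of finite index preserving each minimal prime over that ideal.

The first step towards Theorem \ref{thm:stable} is to find a torsion section.

\begin{lemma}\label{lem:torsion}
Every stable prime $\fq\subset R_A$ is contained in a stable prime that has the same height and finite isotropy.
\end{lemma}

\begin{proof}
Put $m=h(\fq)$. If $m=n$, take the maximal ideal. Otherwise, let $\fq'\supseteq\fq$ be maximal among the stable primes not containing $u_m$. We show that $K(\fq')$ has finite index in $A^*$.

Let $\fy_1,\dots,\fy_s$ be the minimal primes over $\fq'+(u_m)$. Take $\chi\notin K(\fq')$. A minimal prime over $\fq'+(e_\chi)$ is stable, so it contains $u_m$ by maximality. It has codimension one in $R_A/\fq'$, so it is one of the $\fy_i$. Hence $A^*$ is the union of the submodules $K(\fy_i)$. A $\Q_p$-vector space is not a finite union of proper subspaces, so one of the $\fy_i$, say $\fy$, has $K(\fy)$ of finite index. In particular, $R_A/\fy$ is finite over $R$.

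Let $\fr=\fy\cap R$, and let $\cO=(R_A/\fq')_\fy$, a local domain of dimension one. Since $u_m\in\fr$, the ring $\cO/\fr\cO$ is Artinian, and its residue field is finite over that of $\fr$. Therefore the completion $\hat\cO$ is finite over $\hat R_\fr$. Let $\cO'$ be the quotient of $\hat\cO$ by a minimal prime. The map $\cO\to\cO'$ is injective, by flatness of completion.

An open subgroup of the centre $\Z_p^\times$ acts on $\cO'$, and it fixes the image of $\hat R_\fr$. A finite field extension has only finitely many automorphisms, so some $\ell\ne1$ acts trivially. Then $e_{\ell\chi}\equiv e_\chi$ modulo $\fq'$ for all $\chi$. This means that $(\ell-1)A^*\subseteq K(\fq')$, as required.
\end{proof}

To study a stable prime near a torsion section, we use two results about formal groups over fields.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} (Chai \cite[Thm.~4.3]{Cha08}, for the action of scalars.) Let $X$ be a $p$-divisible formal group over an algebraically closed field of characteristic $p$. A reduced irreducible closed formal subscheme of $X$ that is stable under an open subgroup of $\Z_p^\times$ is a $p$-divisible subgroup.
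\item\label{F2} (Gross \cite[Thm.~3.5]{Gro79}.) Let $\kappa$ be algebraically closed of characteristic $p$. Consider a one-dimensional formal group over $\kappa[[u]]$ with generic height $m$ and special height $m+1$, such that the leading coefficient of its $p$-series is a uniformizer. Then the monodromy representation of its generic fibre surjects onto $\cO_\Delta^\times$, where $\Delta$ is the central division algebra over $\Q_p$ of invariant $1/m$.
\end{enumerate}

In the next two propositions we take $A=(\Z/p^\infty)^d$, so that $R_A=R[[t]]$ with $t=(t_1,\dots,t_d)$.

\begin{prop}\label{prop:charp}
Let $1\le m\le n$, and let $\fq$ be a faithful stable prime with $I_m\subseteq\fq\subseteq I_m+(t)$. Then $\fq=I_mR_A$.
\end{prop}

\begin{proof}
Let $\kappa=\Frac(R/I_m)$. The completed local ring of $(R/I_m)[[t]]$ at $(t)$ is $\kappa[[t]]$. So $\bar\kappa[[t]]$ is faithfully flat over this local ring, and a minimal prime $\fQ$ over $\fq\bar\kappa[[t]]$ contracts to $\fq$. The prime $\fQ$ is preserved by an open subgroup of $\Z_p^\times$. By \ref{F1}, it defines a $p$-divisible subgroup $H$ of $X^d$, where $X$ is the formal group of height $m$ obtained from $\cG$ over $\bar\kappa$. We must show that $H=X^d$.

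Suppose not. Identify $\Hom(X^d,X)\otimes\Q$ with $\Delta^d$, and let $N$ be the left $\Delta$-subspace of maps vanishing on $H$. It is non-zero, because $X^d/H$ is isogenous to a positive power of $X$. We claim that $N$ is also stable under right multiplication by a subgroup of finite index in $\cO_\Delta^\times$.

If $m=n$, then a subgroup of finite index in $\Sn=\cO_\Delta^\times$ preserves $\fQ$. It acts diagonally on $X^d$, and the claim follows.

If $m<n$, then a subgroup of finite index in $\Aut(\bar\kappa/\kappa)$ preserves $\fQ$, and hence $N$. This Galois group acts on $\Delta^d$ by conjugation, through the monodromy representation. The completed local ring of $R/I_m$ at $I_{m+1}$ is a power series ring in $u_m$, so \ref{F2} shows that the monodromy is onto $\cO_\Delta^\times$. Since $N$ is a left subspace, the claim follows again.

A subgroup of finite index in $\cO_\Delta^\times$ spans $\Delta$ over $\Q_p$. So $N$ is a sub-bimodule of $\Delta\otimes\Q_p^d$. As $\Delta$ is central simple, $N=\Delta\otimes N_0$ for a non-zero subspace $N_0\subseteq\Q_p^d$. Any non-zero $\chi\in N_0\cap\Z_p^d$ has $e_\chi\in\fQ$, and so $e_\chi\in\fq$. This contradicts faithfulness.
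\end{proof}

In characteristic zero we reduce to a formal torus. Rigidity statements for formal tori over $p$-adic rings are known from work of Hida \cite{Hid11} and Serban \cite{Ser18}. We give a direct proof of the one we need, using the Frobenius trick of \cite{Cha08} in the following form.

\begin{lemma}\label{lem:invariants}
Let $W$ be a complete discrete valuation ring with uniformizer $p$ and residue field $\kappa$. Let $V$ be the completion of $W[[x_1,\dots,x_c]]$ at $(p)$, with $\ell\in\Z_p^\times$ acting by $1+x_i\mapsto(1+x_i)^\ell$. Suppose that $\nu\in V$ and $r\ge1$ satisfy $\ell(\nu)=\ell^r\nu$ for all $\ell$ in an open subgroup. Then $\nu=0$.
\end{lemma}

\begin{proof}
We first show that an element $f/g$ of $V/p=\Frac\kappa[[x]]$ that is fixed by an open subgroup lies in $\kappa$. Write $*$ for the multiplicative group law, and put
\[ F(x,s)=f(x*s)g(x)-f(x)g(x*s)=\sum_\alpha F_\alpha(x)s^\alpha. \]
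Invariance under $1+p^k$ says that $F(x,x^{p^k})=0$, for all large $k$. Suppose that $F\neq0$. Let $a$ be the least $|\alpha|$ with $F_\alpha\ne0$, and let $b$ be the least order of a series $F_\alpha$ with $|\alpha|=a$. For $p^k>b$, the terms of degree $ap^k+b$ in $F(x,x^{p^k})$ are the distinct monomials $x^{\beta+p^k\alpha}$ with $|\alpha|=a$ and $|\beta|=b$, and at least one has a non-zero coefficient. This is impossible, so $F=0$. Since $x$ and $x*s$ are independent variables, $f/g$ is constant.

By induction on $j$, an element of $V/p^j$ that is fixed by an open subgroup lies in $W/p^j$. This applies to $\nu$ for every $j$, so $\nu\in W$. Then $\ell^r\nu=\nu$ for all $\ell$ in an open subgroup, which forces $\nu=0$.
\end{proof}

\begin{prop}\label{prop:char0}
A faithful stable prime $\fq\subseteq(t)$ of $R_A$ is zero.
\end{prop}

\begin{proof}
Choose a local map $R_{(p)}\to W$ to a complete discrete valuation ring with uniformizer $p$ and algebraically closed residue field $\kappa$. Over $W$, the formal group law of $\cG$ is isomorphic to the multiplicative one. The ring $W[[t]]$ is faithfully flat over the localization of $R[[t]]$ at $(p,t)$. Let $\fQ$ be a minimal prime over $\fq W[[t]]$. It contracts to $\fq$, so it contains neither $p$ nor any $e_\chi$ with $\chi\ne0$. It is preserved by an open subgroup $\Gamma\subseteq\Z_p^\times$.

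Suppose that $\fq\ne0$, and let $\fP$ be a minimal prime over $\fQ+(p)$. Then $\fP\ne(p)$. By \ref{F1}, it defines a formal subtorus of $\hat{\mathbb{G}}_m^d$ over $\kappa$, of some dimension $c<d$. After a change of basis in $A^*$, we can choose multiplicative coordinates $1+x_1,\dots,1+x_d$ such that
\[ \fP=(p,x_{c+1},\dots,x_d). \]

Let $\cO$ be the quotient by a minimal prime of the completion of $(W[[x]]/\fQ)_\fP$. This is a complete local domain of dimension one that contains $W[[x]]/\fQ$. Shrinking $\Gamma$, we may assume that it acts on $\cO$. Let $V$ be the ring of Lemma \ref{lem:invariants} in the variables $x_1,\dots,x_c$. The map $V\to\cO$ is equivariant and is an isomorphism on residue fields, and $\cO/p$ is Artinian. So $\cO$ is a finite free $V$-module, of rank $r$ say.

The element $x_d$ lies in the maximal ideal of $\cO$, so $z=\log(1+x_d)$ is defined in the field $\cO[1/p]$. It satisfies $\ell(z)=\ell z$ for $\ell\in\Gamma$. Its norm $\nu\in V[1/p]$ then satisfies $\ell(\nu)=\ell^r\nu$. Multiplying by a power of $p$ and applying Lemma \ref{lem:invariants}, we get $\nu=0$, and so $z=0$. Thus $(1+x_d)^{p^k}=1$ in $\cO$ for some $k$. This says that $\fQ$ contains the Euler class of a non-zero character, a contradiction.
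\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
We have seen that the primes $\fp(B,m)$ are stable. Let $\fq$ be any stable prime, and put $m=h(\fq)$. Replacing $A$ by $A(\fq)$, we may assume that $\fq$ is faithful. Then $\fp(A,m)\subseteq\fq$ by Proposition \ref{prop:standard}, and we must prove equality.

By Lemma \ref{lem:torsion}, there is a stable prime $\fq'\supseteq\fq$ of height $m$ with finite isotropy. Theorem \ref{thm:chai} gives $\fq'\cap R=I_m$. Choose $k$ so large that $p^kA^*$ is free and contained in $K(\fq')$, and let $A'=A/A[p^k]$ be the quotient dual to $p^kA^*$. Then $R_{A'}=R[[t_1,\dots,t_d]]$, and $R_{A'}\to R_A$ is a finite $\Sn$-equivariant map.

The contraction of $\fq'$ to $R_{A'}$ is $I_m+(t)$. The contraction of $\fq$ is therefore a faithful stable prime between $I_m$ and $I_m+(t)$. By Proposition \ref{prop:charp} if $m\ge1$, and by Proposition \ref{prop:char0} if $m=0$, it equals $I_mR_{A'}$. So the primes $\fp(A,m)\subseteq\fq$ have the same contraction along a finite map, and they are equal.
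\end{proof}

\begin{thebibliography}{BCHNP25}

\bibitem[Bal05]{Bal05} P.~Balmer. The spectrum of prime ideals in tensor triangulated categories. \emph{J. Reine Angew. Math.} 588 (2005), 149--168.

\bibitem[BS17]{BS17} P.~Balmer and B.~Sanders. The spectrum of the equivariant stable homotopy category of a finite group. \emph{Invent. Math.} 208 (2017), 283--326.

\bibitem[BCHNP25]{BCHNP} T.~Barthel, N.~Castellana, D.~Heard, N.~Naumann and L.~Pol. Quillen stratification in equivariant homotopy theory. \emph{Invent. Math.} 239 (2025).

\bibitem[BGH20]{BGH20} T.~Barthel, J.~P.~C.~Greenlees and M.~Hausmann. On the Balmer spectrum for compact Lie groups. \emph{Compos. Math.} 156 (2020), 39--76.

\bibitem[BHN$^+$19]{BHN+} T.~Barthel, M.~Hausmann, N.~Naumann, T.~Nikolaus, J.~Noel and N.~Stapleton. The Balmer spectrum of the equivariant homotopy category of a finite abelian group. \emph{Invent. Math.} 216 (2019), 215--240.

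\bibitem[BHN22]{BHN22} T.~Barthel, D.~Heard and N.~Naumann. On conjectures of Hovey--Strickland and Chai. \emph{Selecta Math.} 28 (2022).

\bibitem[BCR97]{BCR97} D.~J.~Benson, J.~F.~Carlson and J.~Rickard. Thick subcategories of the stable module category. \emph{Fund. Math.} 153 (1997), 59--80.

\bibitem[BHLM26]{BHLM} R.~Burklund, M.~Hausmann, I.~Levy and L.~Meier. Periodicity in $G$-spectra. arXiv:2612.04707, 2026.

\bibitem[CI15]{CI15} J.~F.~Carlson and S.~B.~Iyengar. Thick subcategories of the bounded derived category of a finite group. \emph{Trans. Amer. Math. Soc.} 367 (2015), 2703--2717.

\bibitem[Cha96]{Cha96} C.-L.~Chai. The group action on the closed fiber of the Lubin--Tate moduli space. \emph{Duke Math. J.} 82 (1996), 725--754.

\bibitem[Cha08]{Cha08} C.-L.~Chai. A rigidity result for $p$-divisible formal groups. \emph{Asian J. Math.} 12 (2008), 193--202.

\bibitem[Dri74]{Dri74} V.~G.~Drinfeld. Elliptic modules. \emph{Math. USSR-Sb.} 23 (1974), 561--592.

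\bibitem[Gro79]{Gro79} B.~H.~Gross. Ramification in $p$-adic Lie extensions. \emph{Ast\'erisque} 65 (1979), 81--102.

\bibitem[HM25]{HM25} M.~Hausmann and L.~Meier. Invariant prime ideals in equivariant Lazard rings. \emph{Invent. Math.} (2025).

\bibitem[Hid11]{Hid11} H.~Hida. Hecke fields of analytic families of modular forms. \emph{J. Amer. Math. Soc.} 24 (2011), 51--80.

\bibitem[HKR00]{HKR00} M.~J.~Hopkins, N.~J.~Kuhn and D.~C.~Ravenel. Generalized group characters and complex oriented cohomology theories. \emph{J. Amer. Math. Soc.} 13 (2000), 553--594.

\bibitem[HS98]{HS98} M.~J.~Hopkins and J.~H.~Smith. Nilpotence and stable homotopy theory II. \emph{Ann. of Math.} 148 (1998), 1--49.

\bibitem[HS99]{HS99} M.~Hovey and N.~P.~Strickland. Morava $K$-theories and localisation. \emph{Mem. Amer. Math. Soc.} 139 (1999), no.~666.

\bibitem[KL24]{KL24} N.~J.~Kuhn and C.~J.~R.~Lloyd. Chromatic fixed point theory and the Balmer spectrum for extraspecial $2$-groups. \emph{Amer. J. Math.} 146 (2024).

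\bibitem[Mat15]{Mat15} A.~Mathew. A thick subcategory theorem for modules over certain ring spectra. \emph{Geom. Topol.} 19 (2015), 2359--2392.

\bibitem[Mat16]{Mat16} A.~Mathew. The Galois group of a stable homotopy theory. \emph{Adv. Math.} 291 (2016), 403--541.

\bibitem[MNN17]{MNN17} A.~Mathew, N.~Naumann and J.~Noel. Nilpotence and descent in equivariant stable homotopy theory. \emph{Adv. Math.} 305 (2017), 994--1084.

\bibitem[MNN19]{MNN19} A.~Mathew, N.~Naumann and J.~Noel. Derived induction and restriction theory. \emph{Geom. Topol.} 23 (2019), 541--636.

\bibitem[OAI26a]{OAI-cyc} OpenAI. Cyclic length and chromatic fixed-point loss. Preprint, \url{github.com/openai/math}, 2026.

\bibitem[OAI26b]{OAI-chai} OpenAI. Stabilizer orbits and thick tensor ideals of dualizable $K(n)$-local spectra. Preprint, \url{github.com/openai/math}, 2026.

\bibitem[Ser18]{Ser18} V.~Serban. An infinitesimal $p$-adic multiplicative Manin--Mumford conjecture. \emph{J. Th\'eor. Nombres Bordeaux} 30 (2018), 393--408.

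\bibitem[Str97]{Str97} N.~P.~Strickland. Finite subgroups of formal groups. \emph{J. Pure Appl. Algebra} 121 (1997), 161--208.

\bibitem[Tre15]{Tre15} D.~Treumann. Representations of finite groups on modules over K-theory. With an appendix by A.~Mathew. arXiv:1503.02477, 2015.

\end{thebibliography}

\end{document}
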